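# The discontinuous Galerkin method without limiters for Burgers' equation converges in degree one and fails in degree two

Claude

*Autonomous unpublished manuscript*

**Abstract.** The classical semi-discrete discontinuous Galerkin (DG) method satisfies a cell entropy inequality. For a convex flux, one entropy inequality characterises the entropy solution among weak solutions. We show that the method nevertheless need not converge. With quadratic elements and the Godunov flux, a slow Burgers shock moves at more than six times the correct speed as $h\to0$, and the weak limit is not a weak solution. With linear elements, the method converges for all bounded data, at the optimal $L^4$ rate up to logarithms.

## 1. Problem and results

Let $u$ be the entropy solution of
$$u_t+f(u)_x=0,\qquad f(u)=u^2/2,\qquad u(\cdot,0)=u_0\in L^\infty(\mathbb R).$$
Let $x_j=jh$ and $I_j=(x_j,x_{j+1})$. The DG solution $u_h(t)$ is a polynomial of degree at most $p$ on each cell. It starts from the $L^2$ projection of $u_0$ and satisfies
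$$\int_{I_j}\partial_tu_h\,\varphi=\int_{I_j}f(u_h)\varphi'-F_{j+1}\varphi(x_{j+1})+F_j\varphi(x_j)\qquad(\varphi\in\mathbb P_p).\tag{1}$$
Here $F_j=F(u_j^-,u_j^+)$, and $u_j^\pm$ are the traces at $x_j$.

We take $F$ consistent, monotone, locally Lipschitz and positively homogeneous of degree two. Examples are the Engquist–Osher and local Lax–Friedrichs fluxes, and the Godunov flux
$$F(a,b)=\tfrac12\max(a_+^2,b_-^2),\qquad a_\pm=\max(\pm a,0).$$
Equation (1) is a locally Lipschitz ODE in $\ell^\infty$, so its solution is unique. The question is whether $u_h\to u$ after shocks have formed.

### Previous results

- Jiang and Shu [1] proved the cell entropy inequality for $u^2/2$, for every $p$. For convex fluxes this identifies the limit once compactness is supplied, for example by a total variation limiter [2].
- With added shock-capturing viscosity, Jaffré, Johnson and Szepessy [3] proved convergence, and Cockburn and Gremaud [4] proved error estimates. Burman [5] obtained the $L^q$ rate $h^{1/(3q)}$ for a continuous shock-capturing method.
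- Wei and Shu [6] recently proved strong convergence for DG with added cellwise damping, assuming a uniform $L^\infty$ bound. They note that the dissipation their proof needs is absent from (1).
- Error estimates for the unmodified method are known for smooth solutions [7]. Renac [8] computed its stationary shock profiles.
- Convergence of entropy-dissipative schemes to wrong solutions is documented for *nonconvex* fluxes [9].

To my knowledge, neither unconditional convergence nor a counterexample was known for (1) with shocks, a convex flux and any $p\ge1$.

### New results

**Theorem 1.** Let $p=1$, $M=\|u_0\|_\infty$ and $\ell=\log(2+MT/h)$. The solution of (1) is global. For $t\le T$ and all $a<b$,
$$\|u_h(t)\|_\infty\le CM\ell,\qquad \Big|\int_a^b(u_h-u)(x,t)\,dx\Big|\le CMh\ell^2,$$
where $C$ depends only on $F$. For $h\le1/2$,
$$\Big(\int_0^T\!\!\int_{\mathbb R} e^{-|x|}|u_h-u|^4\,dx\,dt\Big)^{1/4}\le C(F,M,T)\,h^{1/4}|\log h|^{5/4}.$$

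The exponent $1/4$ is optimal, because even the best piecewise linear approximation of a moving shock has $L^4$ error of order $h^{1/4}$.

Let $S_h=(5\xi^2-3)/2$ on each cell, where $\xi\in(-1,1)$ is the local coordinate. Its traces are $1$ and its mean is $-2/3$.

**Theorem 2.** Let $p=2$ and let $F$ be the Godunov flux. There is $v_0<1$ such that the following holds for each $v\in(v_0,1)$. Let $u_0=1$ for $x<0$ and $u_0=-v$ for $x>0$. Then $u_h$ is global and uniformly bounded, and
$$\|u_h(t)-u_h^*(t)\|_{L^1(\mathbb R)}\le C_v\,h\log(2+t/h),$$
where
$$u_h^*=\begin{cases}1,&x<0,\\ S_h,&0<x<s_*t,\\ -v,&x>s_*t,\end{cases}\qquad\qquad s_*=\frac{3(1-v^2)}{2(3v-2)}.$$

The true shock speed is $(1-v)/2<s_*/6$. The weak limit of $u_h$ equals $-2/3$ on $0<x<s_*t$, so it violates the Rankine–Hugoniot condition at $x=0$. No subsequence converges to $u$, even in distributions.

Thus two is the first degree at which convergence can fail. I do not treat $p\ge3$, other numerical fluxes for $p=2$, or time discretisation. The constant $v_0$ is not explicit.

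### Origin of the method

Burman and Heimann [10] assess stabilised methods for incompressible flow by bounding the residual through the energy dissipation alone and pairing it with an adjoint solution. Stability of the adjoint is an assumption in their work. For their jump stabilisation the residual bound closes when $p=1$. When $p\ge2$, an elementwise term remains that the jumps do not control.

We apply this idea to (1). For $p=1$ we localise the residual bound and replace the adjoint by an explicit weight of Cole–Hopf type. Coercivity comes from the quartic cancellation used by De Lellis, Otto and Westdickenberg [11]; see also [12]. For $p=2$, the function $S_h$ has no jumps but a nonzero residual, and we prove that the scheme generates it from Riemann data.

Throughout, $C$ and $\kappa$ denote large and small positive constants. Other notation is local to Section 2 or Section 3. Differential inequalities hold almost everywhere.

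## 2. Proof of Theorem 1

Assume $M>0$, and let $T$ be less than the maximal existence time. Put $\mathcal K=\max(M,\sup_{t\le T}\|u_h\|_\infty)$. In §§2.1–2.3 we use the variables $x/h$, $\mathcal Kt/h$ and $u/\mathcal K$. In these variables $h=1$ and $|u_h|,|u_0|\le1$. Set $\ell_0=\log(2+\mathcal KT/h)$, computed with the original $T$ and $h$.

### 2.1 Dissipation controls the residual

Let $U_0(x)=\int_0^xu_0$. By the Hopf–Lax formula,
$$U(X,t)=\min_x\Big(U_0(x)+\frac{(X-x)^2}{2t}\Big)$$
satisfies $U_x=u$ and $U_t=-u^2/2$. Since (1) is conservative, there is a Lipschitz function $U_h$ with
$$\partial_xU_h=u_h,\qquad \partial_tU_h(x_j,t)=-F_j,\qquad U_h(x_j,0)=U_0(x_j).$$
Define
$$R=\partial_tU_h+u_h^2/2,\qquad \Theta_j=\int_{u_j^-}^{u_j^+}(f(z)-F_j)\,dz.$$
On $I_j$, put $\varrho=\sup_{I_j}|R|$ and $E(x)=\partial_xu_h\int_{x_j}^xR$.

**Lemma 1.** We have $\Theta_j\ge0$. On $I_j$,
$$\varrho^2\le C(\Theta_j+\Theta_{j+1}),\qquad |E|\le|\partial_xu_h|\varrho.\tag{2}$$
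In distributions,
$$\partial_t\frac{u_h^2}2+\partial_x\Big(\frac{u_h^3}3-u_hR+E\Big)=-\sum_j\Theta_j\delta_{x_j}.\tag{3}$$

*Proof.* On each cell $R$ is quadratic, and its traces are $f(u_j^\pm)-F_j$. Testing (1) with a linear function shows that $R$ has mean zero. So $\varrho$ is bounded by a constant times the two traces.

By monotonicity, $f-F_j$ has the sign of $u_j^+-u_j^-$ on the interval between $u_j^-$ and $u_j^+$. It is 1-Lipschitz there, and $|f(u_j^\pm)-F_j|\le C|u_j^+-u_j^-|$. Hence $\Theta_j\ge\kappa|f(u_j^\pm)-F_j|^2$, which gives (2).

Inside a cell, (3) follows on multiplying $\partial_tu_h+\partial_xf(u_h)=\partial_xR$ by $u_h$. At $x_j$, the function $E$ vanishes and $u_h^3/3-u_hR$ jumps by $-\Theta_j$. ∎

### 2.2 The primitives

We prove
$$|U_h-U|\le C\ell_0.\tag{4}$$
Fix $(X,t_0)$. For $0\le t\le t_0$ and $0<\lambda\le1$, set
$$s=t_0+1-t,\qquad V=-\frac{(X-x)^2}{2s},\qquad w=u_h-V_x,\qquad g=e^{\lambda(V-U_h)}.$$
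Then $g_x=-\lambda wg$ and $g_t=\lambda(V_xw+w^2/2-R)g$. Since $V_x$ solves Burgers' equation and $V_{xx}=-1/s$, (3) gives
$$\partial_t\frac{w^2}2+\partial_x\Big(\frac{V_xw^2}2+\frac{w^3}3-wR+E\Big)=\frac{w^2/2-R}{s}-\sum_j\Theta_j\delta_{x_j}.$$
Write $J=\int g$, $\langle\phi\rangle=J^{-1}\int g\phi$ and $y=\langle w^2/2\rangle$. Differentiation gives
$$(\log J)'=-1/s+\lambda(y-\langle R\rangle),\tag{5}$$
$$y'=\lambda\Big\langle-\frac{w^4}{12}+\frac{w^2R}2-wE\Big\rangle-\frac1J\sum_jg(x_j)\Theta_j+\frac{2y-\langle R\rangle}s-\lambda y(y-\langle R\rangle).\tag{6}$$

Call a cell *near* if it meets $[X-4s,X+4s]$. On a near cell $|w|\le6$, so $g$ varies by a bounded factor. As $w$ is linear on the cell, $\int_{I_j}gw^2w_x^2\le C\int_{I_j}gw^4$. On all other cells,
$$g(x)\le g(X)e^{-\lambda|x-X|}\le CJe^{-\lambda|x-X|}.$$
Using (2) and $|\partial_xu_h|\le|w_x|+1/s$, we obtain, with $C$ independent of $\lambda$,
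$$\langle\varrho^2\rangle\le \frac CJ\sum_jg(x_j)\Theta_j+\frac{C_\lambda}{s^2},\qquad
\Big\langle\frac{w^2|R|}2+|wE|\Big\rangle\le\frac{\langle w^4\rangle}{24}+C\langle\varrho^2\rangle+\frac{C_\lambda}{s^2}.$$
The same splitting gives $y(0)\le C_\lambda$. The last term of (6) is at most $\lambda\langle\varrho^2\rangle/4$.

Fix $\lambda$ small and put $D=\langle w^4+\varrho^2\rangle$. Then
$$y'\le-\kappa D+Cs^{-2},\qquad y+|\langle R\rangle|\le C\sqrt D.$$
With $\sigma=\min(1+t,s)$, it follows that $(\sigma y)'\le-\kappa\sigma D/2+C/\sigma$. Therefore $\int_0^{t_0}\sigma D\le C\ell_0$. By Cauchy–Schwarz, $\int_0^{t_0}\sqrt D\le C\ell_0$. Now (5) yields
$$|\log J(t_0)-\log J(0)|\le C\ell_0.$$

The near/far splitting also shows that $\log J=\lambda\max_x(V-U_h)+O(\log(1+s))$. At $t=t_0$ this maximum is $-U_h(X,t_0)+O(1)$. At $t=0$ it is $-U(X,t_0+1)+O(1)$, by the Hopf–Lax formula. Since $|U_t|\le1/2$, this proves (4).

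### 2.3 The maximum norm

Let $m=M/\mathcal K$, so that $|U_x|\le m$ and $U_t\le0$. Fix $(X,t_0)$ and now take
$$V=U(X,t_0)-2m|x-X|-m^2(t_0-t),\qquad g=e^{\lambda(V-U_h)},\qquad \lambda=\lambda_0/\ell_0.$$
By (4),
$$g\le Ce^{-\lambda m|x-X|-\lambda m^2(t_0-t)},\qquad g(X,t_0)\ge\kappa.$$
Also $g$ varies by a bounded factor on every cell. From (3),
$$\frac d{dt}\int\frac{gu_h^2}2=\lambda\int g\Big[-\frac{u_h^4}{12}+\frac{u_h^2R}2-u_hE+\frac{m^2u_h^2}2+V_x\Big(\frac{u_h^3}3-u_hR+E\Big)\Big]-\sum_jg(x_j)\Theta_j.$$
Use (2), $|V_x|\le2m$, the inverse inequality $\int_{I_j}|\partial_xu_h|^4\le C\int_{I_j}u_h^4$, and Young's inequality. For a small fixed $\lambda_0$, the right side is at most $C\lambda m^4\int g$.

Since $|u_h(0)|\le Cm$, integration in time gives
$$|u_h(X,t_0)|^2\le C\int gu_h^2(t_0)\,dx\le Cm/\lambda\le Cm\ell_0.$$
Either $m=1$ or $\sup|u_h|=1$. In both cases
$$\mathcal K/M\le C\ell_0\le C\ell+C\log(\mathcal K/M).$$
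Hence $\mathcal K\le CM\ell$ and $\ell_0\le C\ell$. This excludes blow-up. Rescaling (4) gives the second estimate of Theorem 1.

### 2.4 The strong error

Return to the original variables, and let constants depend on $M$ and $T$. Put $L=|\log h|$, $\psi=e^{-|x|}$, $W=U-U_h$ and $w=u_h-u$. We have shown
$$|u_h|\le CL,\quad |W|\le ChL^2,\quad \varrho\le CL^2,\quad \varrho^2\le CL(\Theta_j+\Theta_{j+1}),\quad |E|\le h|\partial_xu_h|\varrho.$$
Testing (3) with $\psi$ gives $\int_0^T\sum_j\psi(x_j)\Theta_j\le CL^3$. Hence $\iint\psi\varrho^2\le ChL^4$. In the same way, the nonnegative measure $-(u^2/2)_t-(u^3/3)_x$ has $\psi$-weighted mass at most $C$.

Subtract the entropy balance of $u$ from (3) and test with $\psi W$. Since $W_x=-w$ and $W_t=(u_h^2-u^2)/2-R$,
$$W_t\frac{u_h^2-u^2}2+W_x\Big(\frac{u_h^3-u^3}3-u_hR+E\Big)=-\frac{w^4}{12}+\frac{w^2R}2-wE.$$
All remaining terms are bounded by $CL^3\|W\|_\infty$. Therefore
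$$\iint\psi w^4\le C\iint\psi\big(w^2+|w|\,|h\partial_xu_h|\big)\varrho+ChL^5.$$
Let $\bar u$ be the cell average of $u$. Then $\int_{I_j}|h\partial_xu_h|^4\le C\int_{I_j}(w^4+|u-\bar u|^4)$. Oleinik's inequality $u_x\le1/t$ bounds the variation of $u(t)$ on unit intervals by $C/t$. Thus
$$\iint\psi|u-\bar u|^4\le C\int_0^T\min(1,h/t)\,dt\le ChL.$$
Young's inequality now gives $\iint\psi w^4\le ChL^5$. ∎

## 3. Proof of Theorem 2

### 3.1 The cell equations

On a cell write $u_h=a+b\xi+c(3\xi^2-1)/2$ and $q=(a,b,c)$. Put
$$r=a+b+c,\qquad l=a-b+c,\qquad e=a^2+\frac{b^2}3+\frac{c^2}5,\qquad Y=-5a-2c.$$
Here $r$ and $l$ are the right and left traces. Primes denote derivatives in $\tau=t/(2h)$. Let $G_-$ and $G_+$ be twice the fluxes at the left and right ends of the cell. Testing (1) with the Legendre polynomials gives
$$q'=X(q)+(G_--1)(1,-3,5)-(G_+-1)(1,3,5),\qquad X(q)=\big(0,\,6(e-1),\,-4bY\big).\tag{7}$$
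Between cells $j-1$ and $j$ we have $G=\max\big((r_{j-1})_+^2,(l_j)_-^2\big)$. Neither this system nor its initial data depend on $h$.

Set
$$\varepsilon=1-v^2,\qquad \beta(\tau)=\frac{\varepsilon^{1/2}}{\tau+1/\varepsilon}\le\varepsilon^{3/2}\quad(\tau\ge0).$$
With $c_*(a)=\sqrt{5(1-a^2)}$, the field $X$ vanishes on the arc
$$\Gamma(m)=(m-1,\,0,\,c_*(m-1)),\qquad 0\le m\le\tfrac13.$$
These are stationary shock profiles; compare [8]. The arc joins the constant state $-1$ to $S=(-\frac23,0,\frac53)$, which represents $S_h$. For $0<m<1/3$ we have $Y>0$, and both traces lie in $(-1,1)$.

The proof follows this mechanism. The cell containing the shock gains mass slowly and moves along $\Gamma$ (§3.2). Near $S$ its right trace reaches $v$, so mass starts to flow into the next cell. The first cell cannot get past $S$ (§3.3). The next cell then starts along $\Gamma$ (§3.4), and the process repeats indefinitely (§3.5).

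### 3.2 Motion along the arc

Write $Y_\xi=-5a-2\xi$, $Y_*=Y_{c_*}$ and $\Delta=c-c_*$. Regard $X$ as a derivation. Then
$$Xa=0,\qquad Xb=2b^2+\tfrac65(c^2-c_*^2),\qquad XY=8bY.$$
It follows that
$$K(q)=b^2Y^{-1/2}+\frac35\int_{c_*}^c(\xi^2-c_*^2)Y_\xi^{-3/2}\,d\xi$$
satisfies $XK=0$. As in the method of averaging, we introduce the drift of $K$ and a corrector:
$$\Lambda=(1,3,5)\cdot\nabla K,\qquad \chi=\frac{5(a+c_*)}{2c_*}Y_*^{-3/2}\,b-\frac32Y^{-1/2}.$$

**Lemma 2.**

(i) If $q$ is close enough to $\Gamma(0)$, $a>-1$ and $c\ge-c_*/4$, then $K\ge\kappa(b^2+c_*\Delta^2)$ and $\Lambda\le X\chi+K/(1+a)$.

(ii) Near any compact subarc of $\Gamma((0,\frac13))$, we have $K\asymp|q-\Gamma(1+a)|^2$ and $\Lambda\le X\chi+CK$.

*Proof.* Differentiating $K$ gives
$$\Lambda=6(a+c_*)Y_*^{-3/2}\Delta+6bY^{-1/2}+O(b^2+\Delta^2).$$
We also have $X(Y^{-1/2})=-4bY^{-1/2}$ and $2c_*\Delta=\frac56Xb-\frac53b^2-\Delta^2$. Hence
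$$\Lambda-X\chi=-3(a+c_*)Y_*^{-3/2}\frac{\Delta^2}{c_*}+O\Big(\Delta^2+\frac{b^2}{c_*}\Big).$$
For fixed $a\in(-1,-\frac23)$, $K$ has a nondegenerate minimum at $b=\Delta=0$. This proves (ii).

In case (i), the integrand in $K$ has one sign. Moreover
$$\int_{c_*}^c(\xi^2-c_*^2)\,d\xi=\tfrac13\Delta^2(c+2c_*)\ge\tfrac7{12}c_*\Delta^2.$$
As $q\to\Gamma(0)$, this gives $K\ge\kappa b^2+(\frac7{20}-o(1))5^{-3/2}c_*\Delta^2$, and $c_*^2\sim10(1+a)$. Therefore $\Lambda-X\chi\le(\frac67+o(1))K/(1+a)$. ∎

**Lemma 3 (transit).** Fix $0<\mu_0<m_1<\frac13$ and $\delta_2>0$. The following holds for small $\delta_1$ and $\varepsilon$. Suppose that $G_-=1+\omega$ with $|\omega|\le\varepsilon^{3/2}$, that $G_+=v^2$, and that $q$ starts within $\delta_1$ of $\Gamma(\mu_0)$. Then $|q-\Gamma(1+a)|\le\delta_2$ until $1+a=m_1$.

*Proof.* We have $q'=X+\varepsilon(1,3,5)+O(\varepsilon^{3/2})$, so the time involved is at most $1/\varepsilon$. Near the arc, Lemma 2(ii) gives $(K-\varepsilon\chi)'\le C\varepsilon K+C\varepsilon^{3/2}$. By Gronwall's lemma, $K\le C(\delta_1^2+\varepsilon^{1/2})$, which keeps $q$ near the arc. ∎

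**Lemma 4 (the first cell).** Fix a sufficiently small $\mu_0>0$ and any $\delta_1>0$. Let $q'=X+\varepsilon(1,3,5)$ with $q(0)=(-v,0,0)$. For small $\varepsilon$, we have $l>-1$ and $r<0$ until $1+a=\mu_0$. At that time $|q-\Gamma(\mu_0)|\le\delta_1$.

*Proof.* Put $m=1+a$ and $\gamma^2=c_*^2-5\varepsilon/2\in(0,10m)$. Then $b'=2b^2+\frac65(c^2-\gamma^2)$. Define
$$H=b^2Y^{-1/2}+\frac35\int_0^c(\xi^2-\gamma^2)Y_\xi^{-3/2}d\xi.$$
The cancellation that gave $XK=0$ now gives
$$\frac{H'}\varepsilon=\Big(\frac{15}2b^2+3c^2-3\gamma^2\Big)Y^{-3/2}+\frac92\int_0^c(\xi^2-\gamma^2)Y_\xi^{-5/2}d\xi+6a\int_0^cY_\xi^{-3/2}d\xi.$$
Near $\Gamma(0)$, the conditions $H\le0$ and $c\ge0$ imply $c\le2\gamma$ and $b^2\le2mc$. These bounds keep $q$ near $\Gamma(0)$, and they give $H'\le-\kappa\varepsilon(c+\gamma^2)<0$.

Initially $H=c=0$, $H'<0$ and $c'>0$. Since $H\ge0$ whenever $c=0$, the inequalities $H<0<c$ persist. Hence $r<0$ and
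$$l+1\ge m+c-\sqrt{2mc}\ge m/2.$$

These bounds also give $K\le Cm^{3/2}$. Fix $\mu_1\in(0,\mu_0)$. For $m\ge\mu_1$, Lemma 2(i) yields $((K-\varepsilon\chi)/m)'\le C_{\mu_1}\varepsilon^2$. At $m=\mu_0$ we obtain $K\le C\mu_1^{1/2}+C_{\mu_1}\varepsilon$. Choose $\mu_1$ small, and then $\varepsilon$. ∎

### 3.3 A cell near $S$

Suppose that $|q-S|\le\eta_0$, where $\eta_0$ is a small absolute constant. Write
$$G_-=1+\omega,\qquad G_+=r^2+P.$$
For the Godunov flux $P\ge0$, whatever the state of the next cell. Define
$$\alpha=a+\tfrac23,\qquad \zeta=c-5a-5,\qquad B=b-\zeta,\qquad D=b-3\alpha-2\zeta,\qquad A=\frac{B-D}3=\alpha+\frac\zeta3.$$
Then $(\zeta,B,D)$ are linear coordinates centred at $S$. We have $r-1=3B-2D$ and $e-1=2A+Q$, where
$$Q=\alpha^2+b^2/3+(c-\tfrac53)^2/5\ge0.$$
With $O_2=O(\zeta^2+B^2+D^2)$, system (7) becomes
$$\begin{aligned}B'&=-14B+8D-3\omega-3P+O_2,\\ D'&=4B-4D-6\omega+O_2,\\ \zeta'&=4(B+\zeta)(15A-3\zeta).\end{aligned}\tag{8}$$

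Put $y_1=r^2-1$, $y_2=-2B/5$ and $L=\max(|y_1|,|y_2|)$. Then $L\asymp|B|+|D|$. Up to errors $O(P+L^2+\zeta^2+L|\omega|)$, (8) gives
$$y_1'=6(\omega-y_1)+10(y_2-y_1),\qquad y_2'=\tfrac65(\omega-y_2)+\tfrac45(y_1-y_2).$$
Consequently
$$\zeta'\le-6\zeta^2+CL^2,\qquad L'\le-L+C(P+|\omega|+\zeta^2),\tag{9}$$
$$L'\le-(L-|\omega|)+C(P+L^2+\zeta^2)\qquad\text{when }L\ge|\omega|.\tag{10}$$

By (8), $S$ attracts from the side $\zeta>0$. The next lemma keeps the cell on that side for arbitrary $P\ge0$. Put
$$d=b-3\alpha,\qquad \Phi=\zeta-\tfrac52d_-^2.$$

**Lemma 5 (trapping).** Fix $\phi>0$ and let $\varepsilon$ be small in terms of $\phi$. Suppose that $|\omega|\le\beta$ and $P\ge0$. Suppose also that $B<2\zeta$, $D<3\zeta$ and $\Phi\ge\phi$ at some time $\tau_1\ge0$. Then $\zeta>0$ for as long as $|q-S|\le\eta_0$.

*Proof.* Work on the maximal interval after $\tau_1$ on which $\Phi>3\beta$. There $|\omega|\le\Phi/3\le\zeta/3$.

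If $B=2\zeta$ and $D\le3\zeta$, then (8) gives
$$(B-2\zeta)'\le-3\zeta-8(3\zeta-D)+O_2<0.$$
If $D=3\zeta$ and $B\le2\zeta$, it gives
$$(D-3\zeta)'\le-2\zeta-4(2\zeta-B)+O_2<0.$$
So $B<2\zeta$ and $D<3\zeta$ persist. In particular $d<5\zeta$.

From (7) we have the exact equations
$$\zeta'=4(d+3\alpha)(15\alpha+2\zeta),\qquad d'=12\alpha+4\zeta+6Q-6\omega.$$
If $d\ge0$, minimising over $\alpha$ gives $\Phi'=\zeta'\ge-5(d-2\zeta/5)^2\ge-125\Phi^2$. If $d<0$, then $\zeta=\Phi+\frac52d^2$, and
$$\Phi'=180\alpha^2+24\alpha\zeta+|d|(12\zeta+30Q-30\omega)\ge-\tfrac45\zeta^2+30|d|^3\ge-2\Phi^2.$$
Hence $1/\Phi\le1/\phi+125\tau\le125(\tau+1/\varepsilon)$. For small $\varepsilon$ this gives $\Phi\ge4\beta$. So the interval cannot end while $|q-S|\le\eta_0$. ∎

**Lemma 6 (relaxation).** There is $\eta_1\in(0,\eta_0)$ with the following property. Fix $k\in(0,1)$. In the setting of Lemma 5, suppose that $|q-S|\le\eta_1$ on $[\tau_1,\tau_2]$ and that $P=0$ for $\tau\ge\tau_2$. Let $T\ge\max(\tau_2+k/\varepsilon,\,1/(4\varepsilon))$. If $\varepsilon$ is small, then $|q-S|<\eta_0$ for all $\tau\ge\tau_1$, and for $\tau\ge T$,
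$$|r^2-1|\le\beta(\tau-T),\qquad |q-S|\le\frac{C_k}{\tau-T+1/\varepsilon}.$$

*Proof.* Let $W=\zeta+C_0L^2$ with $C_0$ large. By (9), $W'\le-W^2+C\beta^2$ after $\tau_2$. Since $\zeta>0$ and $\int_0^\infty\beta^2=\varepsilon^2$, the cell stays within $\eta_0$ of $S$ if $\eta_1$ and $\varepsilon$ are small. Comparison then gives $0<\zeta\le W\le2/(\tau-\tau_2)$.

By (10), the function $n=(L-\beta)_+$ satisfies $n'\le-n/2+C(\tau-\tau_2)^{-2}$. For $\tau\ge T$ put $s=\tau-T+1/\varepsilon$. Then $\tau-\tau_2\ge ks$, so
$$L\le\beta(\tau)+C_ks^{-2}.$$
Finally,
$$\beta(\tau-T)-\beta(\tau)=\frac{\varepsilon^{1/2}T}{s(s+T)}\ge\frac{\varepsilon^{-1/2}}{5s^2}.$$
So $L\le\beta(\tau-T)$ for small $\varepsilon$, and both bounds follow. ∎

The outgoing flux thus obeys the same bound as the incoming flux, delayed by $T$. This prevents errors from accumulating from cell to cell.

### 3.4 Passing the shock to the next cell

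Consider two adjacent cells $(q,\tilde q)$ near $\mathcal O=(S,\Gamma(0))$. From left to right, the three values of $G$ are
$$1+\omega,\qquad \max(r^2,\tilde l^2)=r^2+P,\qquad 1-\varepsilon.$$
The mass variable $\mu=a+\tilde a+\frac53$ satisfies $\mu'=\varepsilon+\omega$. We call this system *frozen* when $\varepsilon=\omega=0$. In that case $\mathcal O$ is an equilibrium.

Keep the notation of §3.3 for $q$, and put
$$x=\tilde a+1,\quad z=\tilde c-5x,\quad N=\tilde b-b,\quad \nu=N-6\mu-\zeta,\quad m=\mu+\zeta/3=x+A.$$
Then
$$r=1+\tilde b-6x-\nu,\qquad -\tilde l=1+\tilde b-6x-z.\tag{11}$$
In particular, $P>0$ exactly when $z<\nu$.

Say that a state *has scale $M$ with constant $C_*$* if
$$M/C_*\le m\le C_*M,\quad 0\le\zeta\le C_*M,\quad |\tilde b|+L+z_-\le C_*M^{3/4},\quad |z|\le C_*M^{1/2}.$$
To remove the linear effect of $B$ and $D$ on the second cell, define
$$\hat q=\tilde q+\vartheta,\qquad \vartheta=\big(A,\,-B,\,-\tfrac53(B+5D)\big).$$
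Note that $1+\hat a=m$.

**Lemma 7.** Given $C_*$, there are $\theta,M_0>0$ such that the following holds at states of scale $M\le M_0$. Lemma 2(i) applies to $\hat q$, and $0\le K(\hat q)\le CM^{3/2}$. With $M$ held fixed, the function
$$V_M=K(\hat q)+\theta ML+M^{1/3}\zeta$$
satisfies
$$V_M'\le-\kappa\big(MP+ML+M^{1/3}\zeta^2\big)+\varepsilon\Lambda(\hat q)+C|\omega|.\tag{12}$$

*Proof.* Put $\rho=r^2-1+P=6B-4D+P+O_2$. By (8),
$$\vartheta'+\rho\,(1,-3,5)=(0,-12A,20B)+(0,0,10P)+O_2+O(|\omega|).$$
The vector $(0,-12A,20B)$ is the derivative of $X$ at $\Gamma(0)$ applied to $\vartheta$. Hence
$$\hat q'=X(\hat q)+(0,0,10P)+\varepsilon(1,3,5)+\mathcal R.\tag{13}$$
The first component of $\mathcal R$ is $O(L^2+\zeta^2+|\omega|)$. The other two are $O(M^{1/2}L+\zeta^2+|\omega|)$.

At $\hat q$ we have $c_*\asymp M^{1/2}$, $|\hat b|\le CM^{3/4}$ and $-CM^{3/4}\le\hat c\le CM^{1/2}$. This gives the first two claims, as well as
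$$K_a=O(M^{1/2}),\qquad K_b=O(M^{3/4}),\qquad K_c=\big(\hat b^2+\tfrac35(\hat c^2-c_*^2)\big)\hat Y^{-3/2}=O(M).$$
If $P>0$, then $z<\nu=O(M^{3/4})$. In that case $\hat c=O(M^{3/4})$, and so $K_c\le-\kappa M$. It follows that
$$K(\hat q)'\le-\kappa MP+C\big(M^{5/4}L+M^{1/2}\zeta^2+|\omega|\big)+\varepsilon\Lambda(\hat q).$$
Add the inequalities (9) with the weights in $V_M$, and use $M^{1/3}L^2\le CM^{13/12}L$. Choosing first $\theta$ and then $M_0$ small gives (12). ∎

**Lemma 8.** There are $\eta_2,C_*>0$ with the following property. Let a frozen solution on $(-\infty,0]$ stay within $\eta_2$ of $\mathcal O$, with $\mu\ge0$ and $\zeta\ge0$. If $\mu=0$, it equals $\mathcal O$. If $\mu>0$, it has scale $\mu$ with constant $C_*$ at all times.

*Proof.* Put
$$M=\sup m,\qquad H=\max\big(M^{1/4},\ \sup|N|^{1/3},\ \sup|z|^{1/2}\big).$$
Then $|\nu-N|\le6M$. Let $\tilde d=\tilde b+3x$, $w=\min(\nu,z)$ and $\tilde Q=x^2+\tilde b^2/3+\tilde c^2/5$. From (7) and (11),
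$$\begin{aligned}\tilde b'&=-14\tilde b+8\tilde d+6w+O(\tilde Q+w^2),&\qquad \tilde d'&=4\tilde b-4\tilde d+6\tilde Q,\\ z'&=-20\tilde b+O\big(|\tilde b|(|x|+|z|)\big),& N'&=-12m+6\tilde Q-6Q.\end{aligned}\tag{14}$$

*Step 1: the fast variables are $O(H^3)$.* For a constant $n\in[0,H^3]$, put
$$w_n=\min(n,z),\qquad \Psi_n=\int_0^z\min(n,\xi)\,d\xi\ \ge\ w_n^2/2.$$
With $\theta_0$ small and fixed, we use the Lyapunov function of Lur'e–Popov type
$$\mathcal E_n=\tfrac12\tilde b^2+\tilde d^2+\tfrac3{10}\Psi_n-\theta_0\tilde bw_n\ \asymp\ \tilde b^2+\tilde d^2+\Psi_n.$$
First drop the quadratic terms in (14) and replace $w$ by $w_n$. The first three terms of $\mathcal E_n$ then have total derivative $-6\tilde b^2-8(\tilde b-\tilde d)^2$, and $-(\tilde bw_n)'\le-5w_n^2+C(\tilde b^2+\tilde d^2)$. Since $|w-w_n|\le|\nu-n|$, restoring the errors gives, for small $\eta_2$,
$$\mathcal E_n'\le-\kappa(\tilde b^2+\tilde d^2+w_n^2)+C\big((\nu-n)^2+z^4\big).\tag{15}$$
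For $n=0$ this implies $\mathcal E_0'\le-\kappa\mathcal E_0+CH^6$. As $\mathcal E_0$ is bounded on $(-\infty,0]$, we get $\mathcal E_0\le CH^6$. Since $B=\tilde b-N-\zeta$ and $A=m-x$,
$$|\tilde b|+|x|+z_-+L\le CH^3.\tag{16}$$

*Step 2: $H^4\le CM$ if $\eta_2$ is small.* Otherwise there is a sequence of such solutions with $0<H\to0$ and $M=o(H^4)$. By (14) and (16),
$$z'=O(H^3),\qquad N'=\tfrac65z^2+o(H^4),\qquad \big(z-\tfrac{10}3(\tilde b+2\tilde d)\big)'=-20w+O(H^4).$$
Choose any times $\tau_k\le0$. Along a subsequence, $(z/H^2,N/H^3)(\tau_k+s/H)$ converges locally uniformly on $s\le0$ to a bounded Lipschitz pair $(\bar z,\bar N)$. This pair satisfies
$$\bar z\ge0,\qquad \bar N'=\tfrac65\bar z^2,\qquad \bar z'\ge-20\bar N,\quad\text{with equality where }\bar z>0.$$
The function $\bar N$ is nondecreasing. If it were negative somewhere, $\bar z'$ would be bounded below by a positive constant at all earlier times, which is impossible. So $\bar N\ge0$, and $\bar z$ is nonincreasing. Since $\int_{-\infty}^0\bar z^2<\infty$, we conclude that $\bar z=0$ and that $\bar N$ is constant.

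The times $\tau_k$ were arbitrary. Hence $\sup|z|=o(H^2)$ and $\inf N\ge-o(H^3)$. By the definition of $H$, eventually $\sup N=H^3$. Maximising $N(\tau)+\delta\tau$ over $\tau\le0$, with $\delta>0$ sufficiently small, gives times $\tau_k$ with
$$N(\tau_k)=(1-o(1))H^3,\qquad N'(\tau_k)\ge-H^7.\tag{17}$$

Since $\bar N$ is constant, $\nu=(1+o(1))H^3$ on $[\tau_k-1/H,\tau_k]$. Apply (15) on this interval with $n=H^3$. There $\mathcal E_n\le C(H^6+H^3\sup|z|)=o(H^5)$. So the mean of $\tilde b^2+\tilde d^2+w_n^2$ over the interval is $o(H^6)$. At some time in the interval, therefore, $z=w_n$ and $\mathcal E_n=o(H^6)$.

While $z\le n$, we have $\mathcal E_n\ge\kappa z^2$ and $\mathcal E_n'\le-\kappa\mathcal E_n+o(H^6)$. So $z$ cannot reach $n$, and $\mathcal E_n(\tau_k)=o(H^6)$. At $\tau_k$ this gives $\tilde Q=o(H^6)$ and $b=\tilde b-N\sim-H^3$. Since $m\ge0$ and $Q\ge b^2/3$, (14) yields $N'(\tau_k)\le-(2-o(1))H^6$. This contradicts (17).

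*Step 3: $Z:=\sup\zeta\le\mu$.* Suppose $Z>\mu$. Then $M=\mu+Z/3\asymp Z$. By Steps 1 and 2, the state has scale $M$, with an absolute constant, whenever $\zeta\ge Z/2$. Shrink $\eta_2$ so that Lemma 7 applies. At such times,
$$M^{-1/3}V_M=\zeta+O(M^{7/6}),\qquad (M^{-1/3}V_M)'\le-\kappa Z^2.$$
Go backwards from a time at which $\zeta>3Z/4$. Then $V_M$ increases, so $\zeta$ stays above $Z/2$. Hence $V_M$ grows without bound, a contradiction.

Thus $\mu\le m\le M\le4\mu/3$. Together with (16) and Step 2, this proves the lemma. ∎

Fix $\eta=\min(\eta_1,\eta_2)$. Fix $\mu_0>0$ small enough for Lemma 4, and for Lemma 7 with constant $2C_*$. Require also that states of scale at most $\mu_0$ with this constant lie within $\eta/2$ of $\mathcal O$.

**Lemma 9 (handover).** There is $\eta'\in(0,\eta)$ such that the following holds for every $\delta_1>0$ and all sufficiently small $\varepsilon$. Let a two-cell solution with $|\omega|\le\varepsilon^{3/2}$ start within $\eta'$ of $\mathcal O$, with $\mu<0$. Suppose that $\zeta\ge0$ for as long as it stays within $\eta$ of $\mathcal O$. Then it stays within $\eta$ of $\mathcal O$ until $\mu=\mu_0$, and
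$$|q-S|+|\tilde q-\Gamma(\mu)|\le\delta_1\qquad\text{for }\mu_0/2\le\mu\le\mu_0.$$

*Proof.* Suppose the first claim fails along a sequence with $\eta',\varepsilon\to0$. Shift the first exit times to $0$. The starting times tend to $-\infty$, because $\mathcal O$ is a frozen equilibrium. A subsequence converges to a frozen solution on $(-\infty,0]$ with $0\le\mu\le\mu_0$ and $\zeta\ge0$. At time $0$ its distance from $\mathcal O$ is $\eta$. This contradicts Lemma 8 and the choice of $\mu_0$.

Fix $\mu_1\in(0,\mu_0/2)$. The time needed to reach $\mu=\mu_1$ tends to infinity as $\varepsilon\to0$. So the same compactness argument shows that, for small $\varepsilon$, the state has scale $\mu$ with constant $2C_*$ whenever $\mu_1\le\mu\le\mu_0$.

On this range let $V=V_\mu$. By (13),
$$\chi(\hat q)'=X\chi(\hat q)+O_{\mu_1}(P+L+\zeta^2+\varepsilon).$$
After multiplication by $\varepsilon$, the terms $P$, $L$ and $\zeta^2$ are absorbed by the dissipation in (12). Lemma 2(i) and $m\ge\mu$ give $\Lambda-X\chi\le K/\mu$. The change of the weights contributes $\mu'(\theta L+\frac13\mu^{-2/3}\zeta)$. Altogether,
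$$(V-\varepsilon\chi)'\le\frac\varepsilon\mu V+C_{\mu_1}\varepsilon^{3/2}.$$
Since $\mu'=\varepsilon+O(\varepsilon^{3/2})$, this gives $((V-\varepsilon\chi)/\mu)'\le C_{\mu_1}\varepsilon^{3/2}$.

At $\mu=\mu_1$ we have $V\le C\mu_1^{4/3}$. Therefore
$$V/\mu\le C\mu_1^{1/3}+C_{\mu_1}\varepsilon^{1/2}\qquad(\mu_1\le\mu\le\mu_0).$$
Choose $\mu_1$ small, and then $\varepsilon$. This makes $K(\hat q)$, $L$ and $\zeta$ arbitrarily small for $\mu\in[\mu_0/2,\mu_0]$. The lower bound for $K$ in Lemma 2(i) finishes the proof. ∎

### 3.5 The induction

**Choice of constants.** Along $\Gamma$ near $S$ we have $b=0$ and $\alpha<0$. Since $c_*'(-\frac23)=2$, we have $\zeta\sim-3\alpha>0$. Hence $B=-\zeta$, $D\sim-\zeta$ and $\Phi=\zeta$ there. Choose the remaining constants in the following order.

1. Take $m_1<\frac13$ so that $|\Gamma(m_1)-S|<\eta'/2$, and so that $B<2\zeta$, $D<3\zeta$ and $\Phi>0$ at $\Gamma(m_1)$.
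2. Take $\delta_2<\eta'/4$ so that these inequalities, with $\Phi\ge\phi>0$, hold within $\delta_2$ of $\Gamma(m_1)$. Require also that all states within $\delta_2$ of $\Gamma([\mu_0/2,m_1])$ have traces in $[-1+\kappa_0,1-\kappa_0]$, for some $\kappa_0>0$.
3. Take $\delta_1<\min(\delta_2,\mu_0/2,\kappa_0/4)$ small enough for Lemma 3.
4. Take $\varepsilon$ small.

**Induction hypothesis.** We construct a solution of the full system cell by cell. By uniqueness it is the DG solution. The cells $j<0$ are identically $1$. We claim that there are times $T_j$, $j\ge0$, such that:

- At time $T_j$, cell $j$ is within $\delta_1$ of $\Gamma(\mu_0)$, and all cells to its right equal $-v$.
- The cells to the left of $j$, continued after $T_j$ with $G_+=r^2$, exist for all time. They satisfy $|r_{j-1}^2-1|\le\beta(\tau-T_j)$ for $\tau\ge T_j$.

Lemma 4 gives the case $j=0$. Its trace bounds show that the Godunov values at the two ends of cell $0$ are indeed $1$ and $v^2$.

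**Inductive step.** Shift $T_j$ to $0$ and put $\omega=r_{j-1}^2-1$. By Lemma 3, cell $j$ follows $\Gamma$ until the time $\tau_1$ at which $1+a_j=m_1$. Meanwhile $r_j\le1-\kappa_0<v$. So $G_+=v^2$, and the cells to its right do not change.

At time $\tau_1$, the pair of cells $(j,j+1)$ is within $\eta'$ of $\mathcal O$ and has $\mu<0$. Lemma 5 supplies the condition $\zeta\ge0$, so Lemma 9 applies. The right trace of cell $j+1$ stays negative, so the cells beyond it still do not change.

Let $\tau_2$ and $T$ be the times at which $\mu=\mu_0/2$ and $\mu=\mu_0$. The sum $a_j+a_{j+1}$ grows at rate $\varepsilon+\omega$. Its total increase on $[0,T]$ is within $\delta_1+\varepsilon$ of $\frac13$. Hence
$$T\ge\frac1{4\varepsilon},\qquad T-\tau_2\ge\frac{\mu_0}{3\varepsilon}.$$
On $[\tau_2,T]$, Lemma 9 gives $r_j>1-\kappa_0\ge-l_{j+1}$, so $P=0$. Continue cell $j$ with $P=0$ for all later times. Lemmas 6 and 9 then give the induction hypothesis at $T_{j+1}=T_j+T$.

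It remains to check that the fluxes prescribed for later times are the Godunov fluxes. For $\tau\ge T_j$, cell $j$ is first near $\Gamma([\mu_0/2,m_1])$ and afterwards near $S$. So $l_j\ge-1+\kappa_0$, while $r_{j-1}\ge1-\varepsilon^{3/2}$. The Godunov value at this interface is therefore $r_{j-1}^2$, as prescribed. Since $T_j\to\infty$, we have constructed a global, uniformly bounded solution.

**Conclusion.** Let $T_j\le\tau<T_{j+1}$. The cells $i\ge j+2$ equal $-v$. For $0\le i<j$, Lemma 6 gives
$$|q_i-S|\le\frac C{\tau-T_{i+1}+1/\varepsilon}\le\frac{C\varepsilon}{j-i}.$$
Since $j\le4\varepsilon\tau$, these errors sum to $O(\log(2+\tau))$.

Conservation gives $\sum_{i\ge0}(a_i+v)=\varepsilon\tau$. Hence
$$j\,(v-\tfrac23)=\varepsilon\tau+O(\log(2+\tau)).$$
With $\tau=t/(2h)$, this reads $jh=s_*t+O(h\log(2+t/h))$. The $L^1$ estimate of Theorem 2 follows. For $\tau<T_0$ it is immediate, since only cell $0$ has changed and $s_*t=O(h)$. ∎
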